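\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\End}{\mathrm{End}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\Crit}{\mathrm{Crit}}

\begin{document}
\title[]{Stable components of endomorphisms of $\P^k$ are Carath\'eodory hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq1$ and $d\geq 2$. We show that every stable component of the moduli space of degree $d$ endomorphisms of $\P^k$ is biholomorphic to a precompact open subset of a normal affine variety. In particular it is Carath\'eodory hyperbolic. More generally, on any connected stable family, bounded holomorphic functions separate two conjugacy classes unless both lie on stable algebraic curves. For $k=1$ this is the theorem by which Ji and Xie solved a conjecture of McMullen. An example on $\P^2$ shows that their exact statement does not extend to higher dimension.
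\end{abstract}
\maketitle

\section{Introduction}

\subsection{Stable families of endomorphisms}
Let $k\geq 1$ and $d\geq2$. Let $\End$ be the smooth affine variety of endomorphisms of $\P^k=\P^k(\C)$ of degree $d$. The group $\PGL_{k+1}(\C)$ acts on it by conjugation with finite stabilizers. The geometric quotient $\sM=\sM_d^k$ is a normal affine variety \cite{Lev}.

For $f\in\End$, let $\mu$ be the equilibrium measure, $J$ its support, and $L(f)$ the sum of its Lyapunov exponents. A \emph{repelling $J$-cycle} is a repelling cycle contained in $J$. The \emph{Jacobian} of a cycle of period $n$ is $\det df^n$ at any of its points. We put
$$\PC_N:=\bigcup_{j=1}^N f^j(\Crit f),\qquad \PC:=\bigcup_{N\geq1}\PC_N.$$

Let $X$ be a reduced complex analytic space. A holomorphic map $\Phi:X\to\sM$ is called \emph{stable} if $L\circ\Phi$ is harmonic along every holomorphic disc in $X$. By \cite{BBD,BB,BJX}, this means that the repelling $J$-cycles locally move holomorphically. When $k=1$ it is the structural stability used in \cite{JX24}. A \emph{stable component} is a connected component of the largest open subset of $\sM$ whose inclusion is stable.

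The space $X$ is \emph{Carath\'eodory hyperbolic} if bounded holomorphic functions separate its points. An algebraic curve never has this property, which leads to the following definition.

\begin{defi}
The \emph{flexible locus} $\FL\subset\sM$ is the union of the irreducible algebraic curves in $\sM$ on which $L$ is constant.
\end{defi}

Since $L>0$, these are exactly the stable algebraic curves. For $k=1$, McMullen's rigidity theorem \cite{McM} says that $\FL$ is the flexible Latt\`es locus. In the same paper McMullen conjectured that the quasiconformal moduli space of any other rational map is Carath\'eodory hyperbolic. Ji and Xie \cite[Theorem 1.2]{JX24} proved a stronger statement. If $k=1$, $X$ is connected, and $\Phi$ is a stable injection with $\Phi(X)\not\subset\FL$, then $X$ injects holomorphically onto a precompact subset of a normal affine variety of dimension $2d-2$.

Their proof uses two facts about rational maps. The first is that all but finitely many cycles are repelling, which is false for $k\geq 2$. The second is McMullen's theorem. In higher dimension, the closest result we know is due to Gauthier, Taflin and Vigny \cite{GTV}: multipliers determine a conjugacy class up to finitely many choices outside a proper subvariety of $\sM$. It does not say whether this subvariety can be chosen to avoid a given stable component.

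\subsection{Main results}

\begin{thm}\label{components}
Let $k\geq1$ and $d\geq2$. Every stable component of $\sM_d^k$ is biholomorphic to a precompact open subset of a normal affine variety. In particular it is Carath\'eodory hyperbolic.
\end{thm}

This follows from two results on arbitrary stable families.

\begin{thm}\label{main}
Let $X$ be connected and let $\Phi:X\to\sM_d^k$ be a stable holomorphic injection with $\Phi(X)\not\subset\FL$. Then there are a normal affine variety $Y$ of dimension $\dim\sM_d^k$ and a holomorphic map $i:X\to Y$ such that $i(X)$ is precompact in $Y$ and
$$i^{-1}(i(x))=\{x\}\quad\text{whenever }\Phi(x)\notin\FL.$$
In particular $X$ is Carath\'eodory hyperbolic if $\Phi(X)\cap\FL=\emptyset$.
\end{thm}

\begin{thm}\label{persist}
Let $X$ be connected and let $\Phi:X\to\sM_d^k$ be stable. If $\Phi(X)$ meets $\FL$, then every member of $\Phi(X)$ has a periodic subvariety which is contained in $\PC$ and meets $J$. In particular $\Phi(X)\cap\FL=\emptyset$ as soon as one member has no preperiodic critical point, or no critical point in $J$.
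\end{thm}

The set $\FL$ in Theorem \ref{main} cannot be replaced by a smaller one, because bounded holomorphic functions are constant on every stable algebraic curve. For $k=1$, a connected stable family meeting $\FL$ lies in $\FL$ \cite[Lemma 3.1]{JX24}, so Theorem \ref{main} reduces to the theorem of Ji and Xie. For $k=2$ this dichotomy fails, and $i$ need not be injective; see Section \ref{example}.

To locate $\FL$ we prove an infinitesimal rigidity theorem valid at every point of $\End$.

\begin{thm}\label{rigid}
Let $f\in\End$, and let $\dot f\in T_f\End$ not be tangent to the conjugacy class of $f$. Assume that the Jacobian of every repelling $J$-cycle has derivative zero in the direction $\dot f$. Then $\PC$ contains a periodic hypersurface which meets $J$.
\end{thm}

This gives a necessary condition for lying in $\FL$. We do not classify the maps in $\FL$ when $k\geq2$.

We now sketch the proofs. As in \cite{JX24}, the variety $Y$ comes from reciprocal multipliers and Zariski's Main Theorem. The repelling $J$-cycles are not singled out by an algebraic condition, so we work on a cover of $\sM$ on which they are marked.

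For Theorem \ref{rigid}, homoclinic orbits give linear equations satisfied by the infinitesimal motion of $J$. This step is in the spirit of \cite{Sul,JX23}. We show that these equations cut out an invariant rational subbundle $\sS$ of a fixed vector bundle; see \cite{BE,GTV} for related extensions of local conjugacies. The singularities of $\sS$ define orbifold weights on finitely many postcritical hypersurfaces, as happens for parabolic orbifolds in dimension one \cite{Zdu}. If there are no such hypersurfaces, then $\sS$ is trivial, and so is $\dot f$. Otherwise one of them is periodic and transversally repelling, and this forces it to meet $J$.

\subsection{Structure of the paper}
Section \ref{marked} defines the marked reciprocal Jacobian morphism. Theorem \ref{main} is proved in Section \ref{secmain}, and Theorem \ref{rigid} in Section \ref{secrigid}. Theorems \ref{persist} and \ref{components} are proved in Section \ref{secpersist}. Section \ref{example} contains the example.

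\section{The marked reciprocal Jacobian morphism}\label{marked}

Let $F$ be a lift of $f$ to $\C^{k+1}$ and $G$ its Green function, so that $G\circ F=d\cdot G$. Let $T$ be the Green current and $\omega$ the Fubini--Study form, both of mass one. Then $\mu=T^k$. Let $R_n(f)$ be the set of repelling fixed points of $f^n$ in $J$. We use the following facts.

\begin{itemize}
\item[(F1)] \cite{DS} The set $J$ is totally invariant. Quasi-psh functions are $\mu$-integrable, and $\mu$ gives no mass to locally pluripolar sets. There is a totally invariant proper algebraic set $\sE\subset\PC$ such that $d^{-kn}(f^n)^*\delta_y\to\mu$ for all $y\notin\sE$.

\item[(F2)] \cite{BD99}, \cite[Theorem 1.5]{BDM} The set $\bigcup_nR_n(f)$ is dense in $J$, $\#R_n(f)\sim d^{kn}$, and
$$L(f)=\lim_{n\to\infty}\frac1{nd^{kn}}\sum_{x\in R_n(f)}\log|\det df^n(x)|.$$

\item[(F3)] \cite[Theorem 1.2]{BJX}, \cite[Theorem 1.6 and Proposition 2.2]{BBD} Let $(f_t)$ be a holomorphic family over a ball on which $L$ is pluriharmonic. Then each $R_n(f_t)$ is parametrized by finitely many holomorphic maps of $t$. These maps, for all $n$ together, form a normal family. The graph of each of them is either contained in, or disjoint from, the hypersurface $\{(t,x):x\in\PC_N(f_t)\}$, for every $N$.
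\end{itemize}

Fix integers $\nu_n\geq0$ with $\nu_n\sim d^{kn}$. Let $\widetilde\sN_m$ be the variety of tuples $(f,A_1,\dots,A_m)$, where $A_n$ is a set of $\nu_n$ fixed points of $f^n$ at which $df^n$ has no eigenvalue $0$ or $1$. It is \'etale over $\End$. So it is an invariant open subset of the normalization of $\End$ in $\widetilde\sN_m$, which is affine and on which $\PGL_{k+1}(\C)$ acts with finite stabilizers. Hence it has a geometric quotient $\sN_m$. This quotient is normal of pure dimension $\dim\sM$, and the projection $\pi:\sN_m\to\sM$ is quasi-finite.

\begin{defi}
The \emph{marked reciprocal Jacobian morphism}
$$\tau_m:\sN_m\to\C^{\nu_1}\times\dots\times\C^{\nu_m}$$
has as its $n$-th component the elementary symmetric functions of the numbers $\det df^n(x)^{-1}$, $x\in A_n$.
\end{defi}

\begin{thm}\label{qf}
There is $m\geq1$ such that every point of $\sN_m\setminus\pi^{-1}(\FL)$ is isolated in its $\tau_m$-fiber.
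\end{thm}

\begin{proof}
Let $\chi_{f,n}(z)=\prod(z-\det df^n(x))$, the product being over all fixed points of $f^n$ with multiplicity. Its degree is $1+d^n+\dots+d^{kn}$. Its coefficients are regular functions on $\sM$, because the fixed point scheme is finite and flat over $\End$.

Consider the variety of tuples $([f],q_1,\dots,q_m)$, where $q_n$ is a monic divisor of $\chi_{f,n}$ of degree $\nu_n$. It is finite over $\sM$. The points which are not isolated in their fiber over $(q_1,\dots,q_m)$ form a closed set. Let $B_m\subset\sM$ be its image. The $B_m$ are closed and decreasing, so they equal a fixed set $B$ for large $m$. For such $m$, the morphism $\tau_m$ is quasi-finite outside $\pi^{-1}(B)$. It remains to show $B\subset\FL$.

Let $[f]\in B$. Each $\chi_{f,n}$ has finitely many monic divisors. By K\"onig's lemma there is an infinite sequence $(q_n)$ such that, for every $m$, $[f]$ is a non-isolated point of
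$$\{[g]\in\sM: q_n\mid\chi_{g,n}\text{ for }n\leq m\}.$$
These closed sets stabilize. So there is an irreducible curve $C$ through $[f]$ on which $q_n\mid\chi_{g,n}$ for all $n$.

For $[g]\in C$, every root $\lambda$ of $\chi_{g,n}$ satisfies $\log^+|\lambda|=O(n)$. Both $q_n$ and $R_n(g)$ account for all but $o(d^{kn})$ of these roots. By (F2),
$$L(g)=\lim_{n\to\infty}\frac1{nd^{kn}}\sum_{q_n(\lambda)=0}\log^+|\lambda|.$$
Thus $L$ is constant on $C$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\begin{lem}\label{lift}
Let $X$ be connected and let $\Phi:X\to\sM$ be stable. Then $\nu_n:=\#R_n(f)$ is the same for all $[f]\in\Phi(X)$. For every $m$, the map
$$\Phi_m:X\to\sN_m,\qquad x\mapsto[f,R_1(f),\dots,R_m(f)],\quad\text{where }[f]=\Phi(x),$$
is holomorphic, and $\tau_m\circ\Phi_m$ is bounded. Moreover $\pi$ is a local biholomorphism at each point of $\Phi_m(X)$.
\end{lem}

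\begin{proof}
Let $\Phi(x_0)=[f_0]$, and let $\Gamma$ be the stabilizer of $f_0$. By Luna's slice theorem, a neighborhood of $[f_0]$ is of the form $S/\Gamma$. Here $S\subset\End$ is a $\Gamma$-invariant submanifold through $f_0$ whose tangent space is complementary to that of the conjugacy class.

The sets $R_n(f_0)$, $n\leq m$, are $\Gamma$-invariant. After shrinking $S$ they continue holomorphically to sets $A_n(f)$, $f\in S$. Taking $\nu_n=\#R_n(f_0)$, the tuples $(f,A_1(f),\dots,A_m(f))$ form a slice in $\widetilde\sN_m$ with the same group $\Gamma$. This gives a local holomorphic inverse $\sigma$ of $\pi$.

Let $\widehat X$ be a resolution of the reduced space $X\times_\sM S$. It carries a family on which $L$ is pluriharmonic. By (F3), $R_n=A_n$ near every point of $\widehat X$ above $(x_0,f_0)$. The resolution is proper, so $R_n=A_n$ near $(x_0,f_0)$. Hence $\#R_n$ is locally constant on $X$, and $\Phi_m=\sigma\circ\Phi$ near $x_0$. Boundedness holds because repelling cycles have Jacobians of modulus greater than one.
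\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(\nu_n)$ from Lemma \ref{lift}. By (F2), $\nu_n\sim d^{kn}$. Take $m$ from Theorem \ref{qf} and put $l=\nu_1+\dots+\nu_m$. Let $\sN$ be the component of $\sN_m$ containing $\Phi_m(X)$, and let $Y$ be the normalization of $\C^l$ in $\sN$. Then $Y$ is normal and affine, and $\tau_m=\tilde\tau\circ\eta$ with $\eta:\sN\to Y$ dominant and $\tilde\tau:Y\to\C^l$ finite.

By Zariski's Main Theorem \cite[Tag 03GW]{St}, there is an open set $Y'\subset Y$ such that $\eta^{-1}(Y')$ is the quasi-finite locus of $\tau_m$ and $\eta^{-1}(Y')\to Y'$ is an isomorphism. This locus contains $\Phi_m(x)$ whenever $\Phi(x)\notin\FL$. In particular it is non-empty, so $\dim Y=\dim\sM$.

Put $i=\eta\circ\Phi_m$. Since $\Phi_m$ is injective, $i^{-1}(i(x))=\{x\}$ when $\Phi(x)\notin\FL$. Since $\tilde\tau$ is proper and $\tilde\tau\circ i$ is bounded, $i(X)$ is precompact. The coordinates of a closed embedding $Y\subset\C^q$ then pull back to bounded holomorphic functions on $X$ which separate the fibers of $i$.
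\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{secrigid}

Choose a holomorphic family $(f_t)$ with $f_0=f$ and derivative $\dot f$ at $t=0$. Throughout this section, the Jacobians of all repelling $J$-cycles have derivative zero at $t=0$. The vector $\dot f$ is tangent to the conjugacy class exactly when
\begin{equation}\label{triv}
v\circ f=df(v)+\dot f
\end{equation}
for some holomorphic vector field $v$ on $\P^k$.

We may replace $f$ by an iterate. Indeed, if \eqref{triv} holds for an iterate, then $v(x)$ is the velocity of each repelling periodic point $x$. So \eqref{triv} holds for $f$ at these points, which are Zariski dense.

\subsection{An invariant subbundle}
In a chart of $\P^k$, consider triples $\xi=(a,v,u)$, where $a,u\in\C$ and $v$ is a tangent vector. A family $\phi_t$ of local biholomorphisms acts on them by
\begin{equation}\label{act}
\widehat\phi(a,v,u)=\big(a,\ d\phi_0(v)+a\dot\phi,\ u+(a\partial_t+v)\log\det d\phi_t|_{t=0}\big).
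\end{equation}
This action respects composition. Coordinate changes independent of $t$ therefore define an algebraic vector bundle $\sA$ of rank $k+2$ on $\P^k$. It has a global linear form $a$ and a global section $\partial_u=(0,0,1)$.

The family $(f_t)$ gives a rational map $\widehat f:\sA\dashrightarrow f^*\sA$, which is an isomorphism off $\Crit f$. For a section $\xi$ we write $f^*\xi=\widehat f^{-1}(\xi\circ f)$. If the component $a$ of $\xi$ is constant, put $\ell(\xi)=u-\operatorname{div}v$. By Liouville's formula $\ell(\xi)$ does not depend on the chart, and
\begin{equation}\label{ell}
\ell(f^*\xi)=\ell(\xi)\circ f.
\end{equation}

A \emph{meromorphic} (or \emph{rational}) \emph{subbundle} is a meromorphic (or rational) section of a Grassmann bundle of $\sA$. It is \emph{invariant} if $\widehat f$ maps it to its pull-back by $f$.

\begin{prop}\label{sub}
After replacing $f$ by an iterate, there is an invariant rational subbundle $\sS\subset\sA$ whose general fiber does not contain $\partial_u$ and is not contained in $\ker a$.
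\end{prop}

We need the inverse branches of Briend and Duval \cite{BD01}, whose argument we recall.

\begin{lem}\label{BD}
\textup{(i)} There is $C>0$ such that, for all $N$, $n$ and $y\notin\PC_N$, the map $f^n$ is unramified at $(1-Cd^{-N})d^{kn}$ or more points of $f^{-n}(y)$.

\textup{(ii)} Let $\gamma$ be a compact embedded arc in a projective line, disjoint from $\PC$, and let $\delta>0$. Then all but $o(d^{kn})$ lifts of $\gamma$ by $f^n$ have diameter less than $\delta$.
\end{lem}

\begin{proof}
Let $\Lambda\not\subset\PC$ be a line and let $\Delta\subset\Lambda\setminus\PC_N$ be a topological disc. An unramified inverse branch of $f^j$ on $\Delta$ gives $d^k$ such branches of $f^{j+1}$, unless its image meets $f(\Crit f)$. This does not happen for $j<N$. By B\'ezout's theorem it happens for at most $O(d^{(k-1)j})$ branches when $j\geq N$. So $f^n$ has at least $(1-Cd^{-N})d^{kn}$ unramified branches on $\Delta$. This proves (i).

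The curve $f^{-n}(\Lambda)$ has area $d^{(k-1)n}$. So all but $o(d^{kn})$ of these branches have area at most $d^{-n/2}$. By the area--diameter inequality of \cite{BD01}, their diameters on a compact subset of $\Delta$ tend to zero uniformly. For every $N$ we can choose $\Delta\supset\gamma$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{sub}]
\emph{Step 1: the local construction.}
Choose $N$ with $Cd^{-N}\leq1/2$, and a repelling periodic point $p\in J\setminus(\PC_N\cup\sE)$. After iterating, $p$ is fixed. Let $Q$ be the set of points $q$ such that, for some $m$, $f^m(q)=p$ and $f^m$ is unramified at $q$.

The set $Q$ is dense in $J$. Indeed, by (F1) and Lemma \ref{BD}(i), for every $N'$ it contains a point outside $\PC_{N'}\cup\sE$. Given an open set meeting $J$, such a point has an unramified preimage in it if $N'$ is large.

Let $p(t)$ be the continuation of $p$, and put $w_p=(1,p'(0),0)$ in a fixed chart. By hypothesis $\widehat f(w_p)=w_p$. Also $\widehat f(\partial_u)=\partial_u$, and the other eigenvalues of $\widehat f$ on $\sA_p$ are those of $df(p)$. So the negative powers of $\widehat f|_{\sA_p}$ converge to a projection onto $\C w_p\oplus\C\partial_u$.

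A \emph{history} of a point $x$ is a backward orbit $(x_{-n})_{n\geq0}$ with $x_0=x$, which converges to $p$ and has no critical point among $x_{-1},x_{-2},\dots$. The corresponding inverse branches are defined on a common neighborhood of $x$ and converge to $p$ exponentially fast. The maps $\widehat f^{-1}$ along them differ from the one at $p$ by summable errors. Hence their products converge uniformly near $x$:
$$\lim_{n\to\infty}\widehat f^{-n}(\xi)=a(\xi)\,w_p+\beta(\xi)\,\partial_u .$$
Thus each history gives a germ $\beta$ of holomorphic linear form on $\sA$, with $\beta(\partial_u)=1$.

For $q\in Q$ with $f^m(q)=p$, put $w_q=\widehat f^{-m}(w_p)\in\sA_q$. We claim that
\begin{equation}\label{homoclinic}
\beta(w_q)=0\quad\text{for every history of }q.
\end{equation}
Let $\Gamma_{n,t}$ be the inverse branch of $f_t^{n+m}$ which sends $p$ to $q_{-n}$ when $t=0$. For small $t$ these branches are all defined on a fixed ball around $p$, and they converge to $p(t)$ exponentially fast. Put $\lambda(t)=\det df_t(p(t))$. The functions
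$$\Pi_n(t,z)=\lambda(t)^{n+m}\det d\Gamma_{n,t}(z)$$
converge uniformly to a nowhere vanishing function $\Pi$.

For large $n$, $\Gamma_{n,t}$ has an attracting fixed point $z_n(t)$, and $z_n(t)\to p(t)$ uniformly. The point $z_n(0)=\lim_j\Gamma_{n,0}^j(p)$ lies on a repelling $J$-cycle. By hypothesis $\Pi_n(t,z_n(t))$ has derivative zero at $t=0$. So does its uniform limit $\Pi(t,p(t))$. By \eqref{act},
$$\beta(w_q)=\lim_n\partial_t\log\Pi_n(t,p(t))|_{t=0}=0.$$

For $x\in J$, let $\mathcal B_x$ be the span of the forms $\beta$ of all histories of $x$, over the field of meromorphic germs at $x$. Choose $x_0\in J$ for which its dimension $s$ is maximal. We have $s\geq1$, since $p$ has the constant history. Choose histories giving a basis $\beta_1,\dots,\beta_s$, defined on a small connected neighborhood $U$ of $x_0$. Put $\sS_U=\bigcap\ker\beta_j$. By maximality, its germ at every $x\in U\cap J$ is the annihilator of $\mathcal B_x$.

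If $f^n$ is unramified at $x$, every history of $x$ extends to a history of $f^n(x)$. Comparing dimensions, we get:
\begin{itemize}
\item[($\ast$)] if $x$ and $f^n(x)$ lie in $U\cap J$ and $f^n$ is unramified at $x$, then $\widehat f^n$ maps the germ of $\sS_U$ at $x$ to its germ at $f^n(x)$.
\end{itemize}
Clearly $\partial_u\notin\sS_U$. By (F1) and the density of $Q$, the $\beta_j$ are linearly independent at some $q\in Q\cap U$. By \eqref{homoclinic}, $w_q$ lies in the fiber of $\sS_U$ at $q$. Since $a(w_q)=1$, we get $\sS_U\not\subset\ker a$.

\medskip
\emph{Step 2: extension to $\P^k\setminus\sE$.}
Fix $x_1\in(U\cap J)\setminus\PC$ and an open set $U'\Subset U$ with $\mu(U')>0$. Call a path \emph{good} if it is a finite concatenation of arcs as in Lemma \ref{BD}(ii). Two points of a ball which are not in $\PC$ can be joined by a good path in that ball, because the line through them meets $\PC$ in a countable set.

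Let $\gamma$ be a good path from $x_1$ to $y$. By (F1), at least $(\mu(U')-o(1))d^{kn}$ lifts of $\gamma$ by $f^n$ end in $U'$. By Lemma \ref{BD}(ii), all but $o(d^{kn})$ of these lie in $U$. Push $\sS_U$ forward along such a lift. By ($\ast$), this continues the germ of $\sS_U$ at $x_1$ meromorphically along $\gamma$.

The resulting germ $\sS_y$ is therefore the image under $\widehat f^n$ of the germ of $\sS_U$ at $x$, for all but $o(d^{kn})$ points $x\in f^{-n}(y)\cap U'$. This description does not involve $\gamma$. So the germs $\sS_y$ glue to a meromorphic subbundle $\sS$ on an open set $W_0\supset\P^k\setminus\PC$. The same description shows that $\widehat f(\sS_y)=\sS_{f(y)}$ when $f(y)\notin\PC$.

Let $y\notin\sE$. Since $W_0$ meets $J$, there is $x\in W_0$ with $f^n(x)=y$. Near $x$, the map $f^n$ is a finite branched covering. The meromorphic subbundle $\widehat f^n(\sS)$ of $(f^n)^*\sA$ is constant on its general fibers, so it descends to a neighborhood of $y$. Thus $\sS$ extends to an invariant meromorphic subbundle on $\P^k\setminus\sE$.

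\medskip
\emph{Step 3: rationality.}
Let $H$ be the union of the hypersurfaces contained in $\sE$. By Levi's extension theorem, $\sS$ extends to $W=\P^k\setminus H$. If $H$ is empty we are done. Otherwise we use a growth estimate of Valiron type.

After iterating, a reduced equation of $H$ satisfies $s_H\circ F=s_H^d$. The function $g=G-(\deg H)^{-1}\log|s_H|$ is a continuous psh exhaustion of $W$. It satisfies $dd^cg=T$ and $g\circ f=d\cdot g$, so $g\geq0$.

The Pl\"ucker coordinates of $\sS$ in a rational frame define a meromorphic map $\sigma$ from $W$ to a projective space. It satisfies $\sigma\circ f=K\sigma$, where $K$ is a matrix of homogeneous polynomials of some degree $b$ and $\det K\not\equiv0$. For a local reduced lift $\tilde\sigma$ of $\sigma$, put
$$\theta=dd^c\log\|\tilde\sigma\|,\qquad \psi=\log\frac{\|K\tilde\sigma\|}{\|\tilde\sigma\|}-bG.$$
Then $f^*\theta\leq\theta+bT+dd^c\psi$. The function $\psi$ is bounded above. Up to a constant, it is bounded below by the logarithm of the Fubini--Study norm of $\det K$. So $\psi\in L^1(\mu)$.

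Put $\sT(\theta,r)=\int_W(r-g)^+\,\theta\wedge T^{k-1}$, and let $\mu_r$ be the probability measure $dd^c\max(g,r)\wedge T^{k-1}$. A change of variables and an integration by parts give
\begin{align*}
\sT(\theta,d\cdot r)=\sT(f^*\theta,r)&\leq\sT(\theta,r)+br+\int\psi\,d\mu_r-\int\psi\,d\mu\\
&\leq\sT(\theta,r)+br+O(1).
\end{align*}
Hence $\sT(\theta,r)=O(r)$, which means $\int_W\theta\wedge T^{k-1}<\infty$.

Define $g_0$ like $g$, with $\log\|z\|$ in place of $G$. For large $A$, the function $\max(g_0/2,g-A)$ equals $g_0/2$ on a given compact subset of $W$, and equals $g-A$ near $H$. By Stokes' theorem,
$$\int_W\theta\wedge\omega^{k-1}\leq2^{k-1}\int_W\theta\wedge T^{k-1}<\infty .$$
By Crofton's formula, the restriction of $\sigma$ to almost every line has finite area, and so is rational. Therefore $\sigma$ is rational.
\end{proof}

\subsection{Residues}
We regard $\sS$ as a saturated subsheaf of $\sA$ and put $\sS_0=\sS\cap\ker a$. The projection $\sS_0\to T\P^k$ is generically injective. A prime divisor is \emph{regular} if this projection is injective on the fiber at its general point. All but finitely many prime divisors are regular.

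A section \emph{along} a prime divisor $D$ means a germ at a general point of $D$. The conditions we impose on such sections are linear over the local ring of $D$, so the choice of the point does not matter. Let $\Theta_D$ be the sheaf of holomorphic vector fields tangent to $D$. A section $(0,v,u)$ is \emph{logarithmic} if $v\in\Theta_D$ and $u$ is holomorphic.

If $f^n(D')=D$ with ramification index $e$, we use coordinates in which both divisors are $\{x_1=0\}$ and
$$f^n(x)=(x_1^e,x_2,\dots,x_k).$$
Then $\widehat f^n(0,v,u)=(0,df^n(v),u+(e-1)v(x_1)/x_1)$. So a basis of the logarithmic sections along $D$ pulls back to a basis of those along $D'$.

Suppose that the iterated preimages of $D$ have only finitely many components in total. Then $f$ permutes these components, and $(f^n)^*D=d^nD$ for some $n\geq1$. We call such a divisor \emph{exceptional}. Every other prime divisor has a regular iterated preimage.

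\begin{defi}
A prime divisor $D=\{x_1=0\}$ has \emph{residue} $\rho\in\C$ if $\sS_0$ has a holomorphic section $\xi=(0,v,u)$ along $D$ with
$$v\equiv x_1\partial_1 \bmod x_1\Theta_D,\qquad \ell(\xi)|_D=-\rho .$$
The last condition is equivalent to $u|_D=1-\rho$.
\end{defi}

\begin{lem}\label{res}
\begin{itemize}
\item[(i)] A prime divisor $D$ has at most one residue, written $\rho(D)$.
\item[(ii)] If $f^n(D')=D$ with index $e$, then $D'$ has a residue if and only if $D$ has one, and $\rho(D')=e\rho(D)$.
\item[(iii)] Every residue is $0$ or $1/m$ with $m\geq 1$ an integer. If $\rho(D)=1/m$, then $D$ has a regular iterated preimage with index $m$.
\item[(iv)] If $D$ does not have residue $1$, then all holomorphic sections of $\sS_0$ along $D$ are logarithmic.
\end{itemize}
\end{lem}

\begin{proof}
(i) Two different residues give a section with $v\in x_1\Theta_D$ and $\ell$ a unit. By \eqref{ell}, its pull-back along $D'$ has $v\in x_1^e\Theta_{D'}$ and $u$ a unit. This is impossible if $D'$ is regular. If $D$ is exceptional, we can take $D'=D$ and $e$ arbitrarily large. This is again impossible, since on $\sS_0$ the coordinate $u$ is a rational linear function of $v$.

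(ii) If $\xi$ exhibits a residue $\rho$ of $D$, then $e(f^n)^*\xi$ exhibits the residue $e\rho$ of $D'$. Conversely, take a section exhibiting a residue $\rho'$ of $D'$. Average it over the maps $x_1\mapsto\zeta x_1$, $\zeta^e=1$, which preserve $\sS_0$. The result has the form $e(f^n)^*\xi$, where $\xi$ exhibits the residue $\rho'/e$.

(iii) Along a regular divisor, $v=O(x_1)$ implies $u=O(x_1)$, so the only possible residue is $1$. With (ii) this settles the non-exceptional case. If $D$ is exceptional, then $\rho(D)=d^n\rho(D)$, so $\rho(D)=0$.

(iv) If $\xi=(0,v,u)$ is holomorphic and $v(x_1)$ is a unit, then $x_1\xi/v(x_1)$ exhibits the residue $1$.
\end{proof}

Let $\Sigma$ be the set of prime divisors with residue in $(0,1)$. They are not regular, so $\Sigma$ is finite. By (ii), $f(\Sigma)\subset\Sigma$. By (iii), every member of $\Sigma$ lies in $\PC$. Moreover,
\begin{equation}\label{iso}
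\widehat f:\sS_0\to f^*\sS_0\text{ is an isomorphism along }D'\text{ if }f(D')\notin\Sigma.
\end{equation}
This is clear if $e=1$. If $e\geq2$, then (ii) and (iii) show that neither $D'$ nor $f(D')$ has a non-zero residue. By (iv), the holomorphic sections on both sides are exactly the logarithmic ones, and \eqref{iso} follows.

\begin{prop}\label{empty}
If $\Sigma=\emptyset$, then $\dot f$ is tangent to the conjugacy class of $f$.
\end{prop}

\begin{proof}
We first show that along every prime divisor $D$, the sheaf $\sS$ has a holomorphic section with $a=1$. Fix a rational section $(1,v,u)$ of $\sS$. Whether or not $D$ is exceptional, there is an iterated preimage $D'$ along which $v$ and $\ell$ have poles of order less than the index $e$. Push this section forward and average over the $e$ local inverse branches. The resulting section has holomorphic $v$ and $\ell$, so it is holomorphic.

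Now let $f(D')=D$. Let $\xi$ and $\xi'$ be such sections along $D$ and $D'$. Write $f^*\xi-\xi'=(0,v,u)$. By \eqref{act} and \eqref{ell},
$$v=\varphi\,\partial_1+\text{holomorphic},\qquad u=\partial_1\varphi+\text{holomorphic},$$
with $\varphi$ meromorphic. If $\varphi$ had a pole of order $j\geq1$, then $(x_1/\varphi)(0,v,u)$ would exhibit the residue $j+1$, contrary to Lemma \ref{res}(iii). So $f^*\xi$ is holomorphic.

Together with \eqref{iso}, this shows that $\widehat f:\sS\to f^*\sS$ is an isomorphism in codimension one. Both sheaves are reflexive, because $f$ is flat. So it is an isomorphism.

The finitely generated graded module $M=\bigoplus_jH^0(\sS(j))$ then satisfies $F^*M\cong M$, by flat base change. The pull-back by $F$ of a minimal free resolution is minimal, with all degrees multiplied by $d$. Hence all generators and all relations of $M$ have degree zero. By minimality there are no relations, so $\sS$ is a trivial bundle.

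In particular $\sS$ has a global section with $a=1$. The operator $f^*$ acts on $H^0(\sS)$ and preserves $a$. An $f$-invariant vector field vanishes at all repelling periodic points, so it is zero. Thus $f^*-1$ is invertible on $H^0(\sS_0)$, and $f^*$ fixes a global section $(1,v,u)$. This $v$ satisfies \eqref{triv}.
\end{proof}

\subsection{Expansion across $\Sigma$}
Assume now that $\Sigma\neq\emptyset$. After iterating, there is $D\in\Sigma$ with $f(D)=D$.

Along a member of $\Sigma$ with residue $1/m$ we use the \emph{root chart} $x_1=y_1^m$. Elsewhere we use ordinary charts. Through \eqref{act}, a rational subbundle $E\subset\sS_0$ defines a saturated subsheaf in each chart. By Lemma \ref{res}(ii), over a general point of a member of $\Sigma$ the map $f$ lifts to a local biholomorphism between charts. With \eqref{iso}, we see that for every invariant $E\subset\sS_0$,
\begin{equation}\label{orb}
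\widehat f:E\to f^*E\text{ is an isomorphism in charts, outside codimension two.}
\end{equation}

The next lemma resembles the structure theorem for numerically flat bundles in \cite{DPS}. Its proof uses singular Hermitian metrics in the sense of \cite{Rau}.

\begin{lem}\label{metric}
Let $E\subset\sS_0$ be a non-zero invariant rational subbundle. There are an invariant rational subbundle $E'\subsetneq E$, a Hermitian metric $h$ on $E/E'$ defined outside codimension two, and $n\geq1$, such that $h$ is locally comparable to a smooth metric in each chart and $(f^n)^*h\geq2h$.
\end{lem}

\begin{proof}
Psh functions extend across analytic sets of codimension two, so we discard such sets freely. For $\varepsilon\geq0$, let $\sP_\varepsilon$ be the convex cone of semipositive Hermitian forms $h$ on $E$ such that $\log h+\varepsilon g$ is psh, or identically $-\infty$, on the total space of $E$ in each chart. Here $g$ is a local potential of $T$.

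By \eqref{orb}, $f^*$ preserves $\sP_0$. Define $f_*h$ by summing over the $d^k$ preimages. Each inverse branch of $f$ pulls $T$ back to $T/d$, and $f_*h$ is locally bounded by \eqref{orb}. So $f_*\sP_\varepsilon\subset\sP_{\varepsilon/d}$.

\medskip
\emph{The cone $\sP_0$ is non-zero.}
Let $\lambda\neq0$ be a global section of $E^\vee(j)$ vanishing to high order along $\Sigma$. Then $|\lambda|^2e^{-2jG}\in\sP_{2j}$. Applying $f_*$ repeatedly gives non-zero $h_n\in\sP_{\varepsilon_n}$ with $\varepsilon_n\to0$.

Choose global sections $\xi_1,\dots,\xi_b$ of some $E(l)$ which generate it. By Lemma \ref{res}(iv) they are holomorphic in the root charts. The functions
$$\Psi_n(z,c)=h_n\Big(\sum c_j\xi_j(z)\Big)e^{\varepsilon_nG(z)}$$
have psh logarithms on $\C^{k+1}\times\C^b$. They are homogeneous of degree $2l+\varepsilon_n$ in $z$ and Hermitian in $c$. Rescale $h_n$ so that $\Psi_n$ has maximum one on the product of the closed unit balls.

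By Hartogs' compactness theorem, a subsequence of $\log\Psi_n$ converges in $L^1_{\rm loc}$ to a psh function $\log\Psi\not\equiv-\infty$. The limit defines a Hermitian form on $E$ over a Zariski open set. By the maximum principle, the $h_n$ are locally uniformly bounded in every chart. So this form extends to a non-zero element of $\sP_0$.

\medskip
\emph{Kernels are algebraic.}
Let $0\neq h\in\sP_0$, with associated function $\Psi$. The set $V$ of points near which $\Psi^{-b}$ is not integrable is analytic, by coherence of multiplier ideals \cite{Dem}. It is bihomogeneous, hence algebraic. By the Ohsawa--Takegoshi theorem and Fubini's theorem, for almost every $z$ the fiber $V_z$ is the non-integrability locus of $\Psi(z,\cdot)^{-b}$. This locus is the kernel of $\Psi(z,\cdot)$. So $\ker h$ agrees almost everywhere with a rational subbundle of $E$.

Choose $h\neq0$ for which this subbundle $E'$ has minimal rank. By considering $h+f^*h$, we see that $E'$ is invariant. The form $h$ descends to $E/E'$.

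\medskip
\emph{Determinants are flat.}
Let $h'\in\sP_0$ have generic kernel $E'$. In local frames of $E/E'$, the function $\log\det h'$ is psh \cite{Rau}. Its $dd^c$ descends from the charts and extends to a positive closed $(1,1)$-current $\kappa(h')$ on $\P^k$.

We have $\kappa(h')-\kappa(h)=dd^c\log(\det h'/\det h)$. Restricting to a general line shows that the mass of $\kappa(h')$ does not depend on $h'$. On the other hand $\kappa(f^*h)=f^*\kappa(h)$ has $d$ times the mass of $\kappa(h)$. So $\kappa(h')=0$ for all such $h'$.

This has two consequences. First, $h$ is locally bounded and $\log\det h$ is pluriharmonic, so $h$ is locally comparable to a smooth metric. Second, $\log(\det h'/\det h)$ is pluriharmonic on $\P^k$, hence constant. Apply this to $h'=(f^n)^*h+th$ for all $t\geq0$. We find that the eigenvalues of $(f^n)^*h$ with respect to $h$ are constant.

We compute them at a repelling periodic point $q$. Choose $q$ outside $\Sigma$, in the Zariski open set where $E'\subset E\subset T\P^k$ are subbundles and $h$ is defined. The eigenvalues of the return map on $(E/E')_q$ all have modulus greater than one. So $(f^n)^*h\geq2h$ at $q$, and hence everywhere, when $n$ is a large multiple of the period.
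\end{proof}

\begin{prop}\label{meets}
The divisor $D$ meets $J$.
\end{prop}

\begin{proof}
Let $\rho(D)=1/m$. By Lemma \ref{res}(iii), the root chart of $D$ is isomorphic to a neighborhood of a general point of a regular divisor of residue $1$. In this chart $\sS_0$ is thus a subbundle of the tangent bundle. It is not tangent to $\{y_1=0\}$, and it is preserved by $y_1\mapsto\zeta y_1$ for $\zeta^m=1$. Since $m\geq2$, along $\{y_1=0\}$ it contains the line $\mathbf n=\C\,\partial/\partial y_1$. The lifts of $f$ preserve $\mathbf n$, and $\mathbf n^{\otimes m}$ is the normal bundle of $D$.

Let $E\subset\sS_0$ be an invariant rational subbundle of minimal rank containing $\mathbf n$ along $D$. Apply Lemma \ref{metric} to it. By minimality, $\mathbf n$ injects into $E/E'$ at general points of $D$. So over a dense Zariski open set $D^\circ\subset D$, we obtain a metric on the normal bundle which is locally comparable to a smooth one, and which $f^n$ expands by a fixed factor greater than one.

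Let $s$ be a reduced equation of $D$, and write $s\circ F^j=P_js$. For a homogeneous polynomial $P$, put $\|P\|=|P|e^{-(\deg P)G}$. Then
$$\|s\|\circ f^j=\|P_j\|\,\|s\|.$$
On $D$, the function $\|P_j\|$ is the norm of the normal derivative of $f^j$ for the continuous metric $\|ds\|$.

The measure $T^{k-1}\wedge[D]$ is $f$-invariant and gives no mass to proper subvarieties of $D$. By Poincar\'e recurrence, there is a point of $D$ which is recurrent under $f^n$ and whose orbit stays in $D^\circ$. The two metrics are comparable near this point, so $\|P_j\|$ is unbounded there as $j$ varies.

Suppose that $D\cap J=\emptyset$. Then $\|s\|$ is bounded above and away from zero on $J$. So $\|P_j\|\leq C$ on $J$, with $C$ independent of $j$. The domination principle \cite[Corollary 2.5]{BEGZ} says that a $T$-psh function which is bounded by a constant $\mu$-almost everywhere is bounded by it everywhere. Applied to $(\deg P_j)^{-1}\log\|P_j\|$, it gives $\|P_j\|\leq C$ on $\P^k$. This is a contradiction.
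\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Proposition \ref{empty}, $\Sigma\neq\emptyset$. The divisor $D\in\Sigma$ chosen above is periodic and lies in $\PC$. It meets $J$ by Proposition \ref{meets}.
\end{proof}

\section{Proof of Theorem \ref{persist} and Theorem \ref{components}}\label{secpersist}

\begin{lem}\label{tangent}
If $[f]\in\FL$, then some $\dot f\in T_f\End$ satisfies the hypotheses of Theorem \ref{rigid}.
\end{lem}

\begin{proof}
Let $C$ be an irreducible curve through $[f]$ on which $L$ is constant. Apply Lemma \ref{lift} to its inclusion. Each $\tau_m\circ\Phi_m$ is bounded and holomorphic on $C$, hence constant.

Lift a branch of $C$ to a slice $S$ at $f$. In coordinates on $S$ centered at $f$, write it as $t\mapsto t^j\dot f+O(t^{j+1})$ with $\dot f\neq0$. The Jacobian of a repelling $J$-cycle of $f$ is a holomorphic function near $f$, constant on this branch. So its derivative in the direction $\dot f$ vanishes. Since $0\neq\dot f\in T_fS$, this vector is not tangent to the conjugacy class.
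\end{proof}

\begin{proof}[Proof of Theorem \ref{persist}]
By Lemma \ref{tangent} and Theorem \ref{rigid}, some member of $\Phi(X)$ has the following property for some $N$:
\begin{itemize}
\item[($\dagger$)] there is a forward orbit contained in $J\cap\PC_N$.
\end{itemize}

Consider a family as in (F3), and suppose that $(\dagger)$ holds at $t_0$ for the orbit of $x$. By (F2) and (F3), there are motions $\gamma_j$ of repelling periodic points in $J$ which converge to a holomorphic map $\gamma$ with $\gamma(t_0)=x$. Then $\gamma(t)\in J(f_t)$ for all $t$.

For each $n$, the graph of $t\mapsto f_t^n(\gamma_j(t))$ is contained in or disjoint from the hypersurface in (F3). The limit graph meets this hypersurface over $t_0$. By Hurwitz's theorem it is contained in it. So $(\dagger)$ holds for all $t$. Using the resolutions from the proof of Lemma \ref{lift}, we see that the set where $(\dagger)$ holds is open and closed in $X$. Hence it is all of $X$.

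Let $Z$ be the Zariski closure of an orbit as in $(\dagger)$. The sets $f^n(Z)$ decrease, so they stabilize, and $f$ permutes the components of the limit. One of these components meets $J$. It is the required periodic subvariety. It contains a periodic point by \cite[Theorem 5.1]{Fak}, so $f$ has a preperiodic critical point. Since $J$ is totally invariant, $f$ also has a critical point in $J$.
\end{proof}

\begin{lem}\label{generic}
The maps with a preperiodic critical point lie in a countable union of proper subvarieties of $\End$.
\end{lem}

\begin{proof}
Let $V$ be an irreducible component of $\{(f,x):f^n(x)=x\}$. It is finite and surjective over $\End$. So it suffices to find one $(f,x)\in V$ with $x\notin\PC(f)$.

There is a point $(f_0,x_0)\in V$ with $f_0=[z_0^d:\dots:z_k^d]$. Choose a standard affine chart containing $x_0$, and put $f_c=(z_1^d+c,\dots,z_k^d+c)$ in this chart. No periodic point of $f_0$ has eigenvalue $1$, so $x_0$ continues to points $x_c$ with $(f_c,x_c)\in V$. The coordinates of $x_c$ are periodic under $z^d+c$. For small $c>0$ the orbit of $0$ under $z^d+c$ is strictly increasing, so it contains no periodic point. Hence $x_c\notin\PC(f_c)$.
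\end{proof}

\begin{proof}[Proof of Theorem \ref{components}]
Let $\Omega$ be a stable component. By Lemma \ref{generic} it contains a class with no preperiodic critical point. By Theorem \ref{persist}, $\Omega\cap\FL=\emptyset$. Theorem \ref{main} then gives a holomorphic injection $i=\eta\circ\Phi_m:\Omega\to Y$ with precompact image. By Lemma \ref{lift}, $\Phi_m$ is a local biholomorphism, and $\eta$ is an open immersion near its image. So $i$ is a biholomorphism onto an open subset of $Y$.
\end{proof}

\section{An example}\label{example}

\begin{prop}
There is a connected complex analytic space $X$ with a stable holomorphic injection $\Phi:X\to\sM_4^2$ such that $\Phi(X)\not\subset\FL$ and $X$ is not Carath\'eodory hyperbolic.
\end{prop}

\begin{proof}
Let $\varphi_t=[A_t:B_t]$ be the Legendre family of flexible Latt\`es maps of degree $4$. For a binary quartic form $P$, put
$$f_{t,\varepsilon}=[A_t(x,y):B_t(x,y):z^4+\varepsilon P(x,y)].$$
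When $\varepsilon$ is small, locally uniformly in $t$, the orbit of the critical line $C_0=\{z=0\}$ stays away from $[0:0:1]$. The formula of Dupont and Taflin \cite[Theorem 1.6]{DT} then gives
$$L(f_{t,\varepsilon})=L(\varphi_t)+\log4=\log 8.$$
An endomorphism has finitely many totally invariant lines, and $f_{t,0}$ restricts to $\varphi_t$ on one of them. So $[f_{t,0}]$ is not constant, and it sweeps out a dense subset of a stable algebraic curve $C$.

Fix $t_0$, and choose two distinct points with the same non-preperiodic image under $\varphi_{t_0}$. We can prescribe the values and first derivatives of $P$ at these points. Choose them so that, for $\varepsilon\neq0$ and $f=f_{t_0,\varepsilon}$, the curve $f(C_0)$ has two transverse branches at a point $c$ over this image, with $c\notin C_0$.

In a suitable lift, the last coordinate of $f^n(c)$ is a polynomial in $\varepsilon$ of degree $4^n$. So for all but countably many $\varepsilon$, the orbit of $c$ avoids $C_0$. It also avoids the other critical lines, since the critical points of $\varphi_{t_0}$ are preperiodic. For such $\varepsilon$, the curve $f^{n+1}(C_0)$ has two transverse branches at $f^n(c)$, and the points $f^n(c)$ are distinct. In particular $C_0$ is not preperiodic.

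Suppose that $[f]\in\FL$. By Lemma \ref{tangent} and Proposition \ref{empty}, the construction of Section \ref{secrigid}, applied to an iterate $f^j$, gives $\sS_0\neq0$. If $C_0$ had a residue, then the curves $f^{jn}(C_0)$, $n\geq 1$, would have residues less than $1$. They would be infinitely many non-regular divisors, which is impossible.

So none of these curves has a residue. By Lemma \ref{res}(iv), the foliation defined by a non-zero rational section of $\sS_0$ is tangent to all but finitely many of them. It is then singular at infinitely many points of the orbit of $c$. But a foliation of $\P^2$ has finitely many singular points. Hence $[f]\notin\FL$.

Let $X$ be the union of $C$ and a small representative of the curve germ $\varepsilon\mapsto[f_{t_0,\varepsilon}]$, and let $\Phi$ be the inclusion. Then $X$ is connected, $L$ is constant on $X$, and $X\not\subset\FL$. Every bounded holomorphic function on $X$ is constant on $C$.
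\end{proof}

\end{document}
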